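\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\de}{\partial}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\EH}{\tilde{\mathscr{W}}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\title{On the contact manifolds with maximal CR Yamabe invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a closed contact manifold of dimension $2n+1\ge5$ has the same CR Yamabe invariant as the sphere if and only if it is the standard sphere or a standard connected sum of copies of $S^1\times S^{2n}$. In dimension three the same holds within the class of embeddable CR structures. For finite fundamental group we obtain a sphere theorem, with a gap depending only on the dimension. The main tool is a sharp monotonicity formula for the Green's function of a K\"ahler-Einstein filling. It shows that the filling is almost complex hyperbolic whenever the CR Yamabe constant of its boundary is almost maximal.
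\end{abstract}

\section{Introduction}\label{s:intro}

The \emph{Yamabe invariant} of a closed $m$-manifold is obtained by minimizing the normalized Einstein-Hilbert action in each conformal class, and then maximizing over all classes. Its largest possible value is that of $S^m$, and Kobayashi \cite{Ko} showed that connected sums of copies of $S^1\times S^{m-1}$ reach this value too. By the work of Bray-Neves \cite{BN} and Akutagawa-Neves \cite{AN}, there are no other orientable examples when $m=3$. We know of no such classification for $m>3$. In this paper we solve the corresponding problem of CR geometry in every dimension.

\

Let $(M,\xi)$ be a closed, connected, cooriented contact manifold of dimension $2n+1$, and let $J$ be a strictly pseudoconvex CR structure on $\xi$. For a positive contact form $\theta$ with Webster curvature $W$, put
$$
\Vol(\theta)=\int_M\theta\wedge(d\theta)^n;\qquad
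\EH(J,\theta)=\Vol(\theta)^{-\frac n{n+1}}\int_MW\,\theta\wedge(d\theta)^n .
$$
The \emph{CR Yamabe constant} is $\Y(M,J)=\inf_\theta\EH(J,\theta)$. Jerison and Lee \cite{JL1}, \cite{JL2} proved that
$$
\Y(M,J)\le\Y_n:=2\pi n(n+1),
$$
which is the value for the standard sphere. Following Dietrich \cite{Di}, we define the \emph{CR Yamabe invariant} of $(M,\xi)$ by
$$
\sigma(M,\xi)=\sup_J\ \Y(M,J).
$$
We let $J$ range over the \emph{embeddable} structures. By Boutet de Monvel's theorem \cite{BdM}, this is a restriction only for $n=1$.

Afeltra, Cheng, Malchiodi and Yang \cite{ACMY} studied this min-max problem infinitesimally. They determined the critical points of $\EH$, and related the sign of its second variation on spheres to embeddability. Concerning the value $\Y_n$, the strict inequality $\Y(M,J)<\Y_n$ is known for non-spherical structures when $n\ge2$ \cite{JL3}. Away from the standard sphere it also follows from positive mass theorems, for embeddable structures when $n=1$ \cite{CMY1}, \cite{Ta}, and for spherical ones under further hypotheses, see the survey \cite{Ch}. These results treat one CR structure at a time, and give no gap for the supremum $\sigma$. Upper bounds for a torus-equivariant version of $\sigma$ were found in \cite{LLS}, and a sphere theorem in dimension three, based on the total $Q'$-curvature, in \cite{CaY}. In the opposite direction, Dietrich \cite{Di} proved that attaching a one-handle does not decrease the invariant.

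\

Denote by $M_j$ the contact connected sum of $j$ copies of the standard $S^1\times S^{2n}$, that is, the boundary of a ball with $j$ Weinstein one-handles. In particular $M_0$ is the standard sphere. Our main result is the following.

\begin{thm}\label{t:1}
Let $n\ge1$.
\begin{itemize}
\item[(i)] One has $\sigma(M,\xi)=\Y_n$ if and only if $(M,\xi)$ is contactomorphic to $M_j$ for some $j\ge0$.
\item[(ii)] For each $k$ there is $\varepsilon=\varepsilon(n,k)>0$ with the following property. If $\pi_1(M)$ is generated by $k$ elements and $\sigma(M,\xi)>(1-\varepsilon)\Y_n$, then $(M,\xi)$ is contactomorphic to $M_j$ for some $j\le k$.
\item[(iii)] There is $\varepsilon=\varepsilon(n)>0$ such that, if $\pi_1(M)$ is finite and $\sigma(M,\xi)>(1-\varepsilon)\Y_n$, then $(M,\xi)$ is the standard contact sphere.
\end{itemize}
\end{thm}

The ``if'' part of (i) is essentially contained in \cite{Di}. By (iii), the invariant $\sigma$ distinguishes the standard contact structure on $S^{2n+1}$ from every other one, for instance from those in \cite{Us}, and it does so with a uniform gap.

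Theorem \ref{t:1} comes from a stability statement which needs no topological hypothesis. From now on $N=n+1$.

\begin{thm}\label{t:2}
For every $\delta>0$ there is $\varepsilon=\varepsilon(n,\delta)>0$ with the following property. If $(M,J)$ is embeddable and $\Y(M,J)>(1-\varepsilon)\Y_n$, then $M$ bounds a compact complex manifold whose interior carries a complete K\"ahler metric $\omega$ with
$$
\Ric(\omega)=-(N+1)\omega;\qquad |\mathrm{Rm}-\mathrm{Rm}_0|\le\delta;\qquad \inj\ge\delta^{-1}.
$$
Here $\mathrm{Rm}_0$ is the curvature tensor of constant holomorphic sectional curvature $-2$.
\end{thm}

\begin{rem}
Embeddability cannot be dropped from Theorem \ref{t:2}: the Rossi spheres close to the standard one have CR Yamabe constant $\Y_1$ \cite{CMY2}, and bound no such manifold. The constants $\varepsilon$ come from compactness arguments and are not explicit.
\end{rem}

The closest earlier result is the curvature pinching theorem of Li, Qing and Shi \cite{LQS}, based on \cite{DJ}, for conformally compact Einstein manifolds whose conformal infinity has almost maximal Yamabe constant. There the existence of a filling is an assumption, and the proof uses the Bishop-Gromov inequality. That inequality is not sharp on complex hyperbolic space, so we need a different mechanism.

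We test $\EH$ on the contact form given by harmonic measure. Let $G$ be the Green's function of the filling with pole at $x$, normalized as in \eqref{eq:norm} below. Define a function $\tau$ and a tensor $E$ by
\begin{equation}\label{eq:tau}
G=\int_\tau^\infty\frac{ds}{s^N(1+s)};\qquad
E_{j\bar k}=\tau_{j\bar k}-\frac{\tau_j\tau_{\bar k}}{1+\tau}-\frac{|\de\tau|^2}{\tau}\,g_{j\bar k}.
\end{equation}
On the unit ball with $x=0$ one has $\tau=|z|^2/(1-|z|^2)$, and both $\tau_{jk}$ and $E$ vanish.

\begin{thm}\label{t:3}
Let $Z$ be a compact complex manifold with positive canonical bundle and with strictly pseudoconvex boundary $(M,J)$. Let $\omega$ be its complete K\"ahler metric with $\Ric(\omega)=-(N+1)\omega$. Then, for every choice of the pole,
\begin{equation}\label{eq:deficit}
\int_Z\frac{|\tau_{jk}|^2+|E|^2}{\tau^N(1+\tau)}\,\omega^N\le N^2(2\pi)^N\left(1-\frac{\Y(M,J)}{\Y_n}\right).
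\end{equation}
\end{thm}

Behind \eqref{eq:deficit} is a monotonicity formula valid on any K\"ahler manifold with $\Ric\ge-(N+1)\omega$, and sharp on complex hyperbolic space. It is modelled on Colding's formula for non-negative Ricci curvature \cite{Co}. To reach sharpness we also integrate the complex Hessian by parts, an idea used by Munteanu \cite{Mu} for the bottom of the spectrum. Compare also the use of Green's functions for the positive mass theorem in \cite{AMO}.

Two more steps are needed. A CR manifold may have only singular Stein fillings, so we must produce a smooth $Z$ when $\Y(M,J)$ is close to $\Y_n$. We must also recover the contact structure, and not just the fundamental group, from the geometry of $Z$. For this we construct a plurisubharmonic exhaustion whose critical points have index at most one.

\

The paper is organized as follows. Section \ref{s:prel} collects facts on fillings and on their boundary behaviour. Section \ref{s:flux} contains the monotonicity formula, and Section \ref{s:proofs} the proofs of the three theorems. Singularities are excluded in the Appendix, which is independent of Sections \ref{s:flux} and \ref{s:proofs}.

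\section{Some preliminary facts}\label{s:prel}

We set $d^c=\frac i2(\bar\de-\de)$, so that $dd^c=i\de\bar\de$. On a K\"ahler manifold with $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$, subscripts denote covariant derivatives. Unless stated otherwise we use a unitary frame and sum over repeated indices. For functions $f$ and $(1,0)$-forms $\eta,\zeta$ we write
$$
\Delta f=f_{j\bar j};\qquad \langle\eta,\zeta\rangle=\operatorname{Re}\,\eta_j\overline{\zeta_j};\qquad \dv\eta=\operatorname{Re}\,\eta_{j,\bar j}.
$$
The Riemannian metric is $\omega(\cdot,J\cdot)$, so $|\nabla f|^2=2|\de f|^2$. Bochner's formula reads
\begin{equation}\label{eq:bochner}
\Delta|\de f|^2=|f_{jk}|^2+|f_{j\bar k}|^2+2\langle\de\Delta f,\de f\rangle+\Ric(\de f,\de f).
\end{equation}

Let $u$ be a defining function, negative inside, of a strictly pseudoconvex hypersurface, and let $\theta=d^cu$. In holomorphic coordinates, Fefferman's determinant is
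$$
\mathcal J(u)=(-u)^{N+1}\det\big((-\log(-u))_{j\bar k}\big);
$$
it is smooth and positive up to the hypersurface. By a formula of Li and Luk \cite{LL}, the Webster Ricci form of $\theta$ is the restriction to $\xi$ of
\begin{equation}\label{eq:LL}
-dd^c\log\mathcal J(u)+Nr\,d\theta;\qquad r=\frac{\det(u_{j\bar k})}{\mathcal J(u)}.
\end{equation}
Its trace with respect to $d\theta$ is $W$.

\

An embeddable $(M,J)$ bounds a normal Stein space $X$, smooth up to the boundary, with a finite singular set $\Sigma$ \cite{HL}. Isolated singularities are algebraic \cite{Ar}, so by \cite{BCHM} the space $X$ has a \emph{canonical model} $Z\to X$. This is a projective modification, and an isomorphism over $X\setminus\Sigma$, such that $Z$ has canonical singularities and $K_Z$ is relatively ample. In the Appendix we prove the following.

\begin{pro}\label{p:smooth}
There is $\varepsilon_0(n)>0$ such that, if $\Y(M,J)>(1-\varepsilon_0)\Y_n$, then $Z$ is smooth, $K_Z$ is positive, and $\pi_1(M)\to\pi_1(Z)$ is onto.
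\end{pro}

We next recall the theorem of Cheng and Yau, together with the part of the boundary asymptotics that we need. See \cite{CY}, \cite{LM}, and \cite{vC} for the setting of manifolds.

\begin{pro}\label{p:CY}
Let $Z$ be a compact complex manifold with strictly pseudoconvex boundary $M$ and positive canonical bundle, and let $\varrho$ be a smooth defining function, positive inside. The interior of $Z$ has a complete K\"ahler metric $\omega$ with $\Ric(\omega)=-(N+1)\omega$, bounded curvature and positive injectivity radius. Near $M$,
$$
\omega=\omega_*+dd^cv;\qquad \omega_*=-dd^c\log\varrho-\beta;\qquad \Ric(\omega_*)+(N+1)\omega_*=dd^cf,
$$
where the $(1,1)$-form $\beta$ and the function $f/\varrho^2$ are smooth up to $M$, and $|\nabla^pv|\le C_p\varrho^2$ for all $p\ge0$.
\end{pro}

Changing $\varrho$ changes $\beta$, but not $\omega_*$. In the next lemma $O(\varrho^p)$ stands for $\varrho^p$ times a function smooth up to $M$.

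\begin{lem}\label{l:bdry}
Let $\varrho$ be any smooth defining function, $\ell=-\log\varrho$ and $\theta=-d^c\varrho|_M$. There are functions $r,b$, smooth up to $M$, such that for the metric $\omega_*$
\begin{equation}\label{eq:exp}
\begin{gathered}
|\de\ell|^2=1-r\varrho+O(\varrho^2);\qquad \Delta\ell=N+b\varrho+O(\varrho^2);\\
\ell_{j\bar k}\ell_{\bar j}\ell_k=|\de\ell|^2+O(\varrho^2),
\end{gathered}
\end{equation}
and the Webster curvature of $\theta$ is
\begin{equation}\label{eq:W}
W=2Nb+nNr .
\end{equation}
If $h$ is smooth up to $M$, then $|\de h|^2$, $\langle\de h,\de\ell\rangle$ and $\Delta h$ are $O(\varrho)$, and
\begin{equation}\label{eq:ind}
\Delta(\varrho^sh)=s(s-N)\varrho^sh+O(\varrho^{s+1}).
\end{equation}
Finally, $1/\varrho$ is strictly convex near $M$ for the metric $\omega$.
\end{lem}

\begin{proof}
Put $u=-\varrho$. Choose a $(1,0)$-frame $Z_0,\dots,Z_n$ such that $Z_1,\dots,Z_n$ span $\ker\de u$ and are orthonormal for $dd^cu$, while $Z_0$ is orthogonal to them and $\de u(Z_0)=1$. Let $r$ be the $0\bar0$-component of $dd^cu$; on $M$ it agrees with the function in \eqref{eq:LL}. Let $b=\sum_{\alpha\ge1}\beta_{\alpha\bar\alpha}$. In this frame $dd^c\ell$ is diagonal, with entries $(1+r\varrho)\varrho^{-2},\varrho^{-1},\dots,\varrho^{-1}$. Hence the inverse of $\omega_*=dd^c\ell-\beta$ has components
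$$
g^{0\bar0}=\frac{\varrho^2}{1+r\varrho}+O(\varrho^4);\qquad g^{\alpha\bar0}=O(\varrho^3);\qquad g^{\alpha\bar\gamma}=\varrho\,\delta_{\alpha\gamma}+O(\varrho^2).
$$
This gives \eqref{eq:exp}, the assertions on $h$, and \eqref{eq:ind}.

In holomorphic coordinates $\mu=\varrho^{N+1}\det(g_{j\bar k})$ is smooth and positive, and
$$
\log\mathcal J(u)=\log\mu+b\varrho+O(\varrho^2);\qquad -dd^c\log\mu=(N+1)\beta+dd^cf .
$$
By \eqref{eq:LL}, the Webster Ricci form is $(N+1)\beta+(b+Nr)d\theta$. Taking the trace gives \eqref{eq:W}.

As $\varrho\to0$ we have $\ell_{j\bar k}=g_{j\bar k}+o(1)$ for $\omega_*$. Since $|\de\ell|^2$ and $\Delta\ell$ are smooth up to $M$, differentiating $|\de\ell|^2$ gives $\ell_{jk}\ell_{\bar k}=-\ell_j+o(1)$, while \eqref{eq:bochner} gives $|\ell_{jk}|^2=1+o(1)$. Thus $|\ell_{jk}+\ell_j\ell_k|=o(1)$. It follows that $(e^\ell)_{jk}=o(e^\ell)$, whereas $(e^\ell)_{j\bar k}\ge(1-o(1))e^\ell g_{j\bar k}$. These estimates persist for $\omega$, which is asymptotic to $\omega_*$ in $C^1$.
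\end{proof}

By \eqref{eq:ind}, for $0<s<N$ the function $\varrho^s$ is superharmonic near $M$, both for $\omega_*$ and for $\omega$. So there is a minimal positive Green's function $G$ with any given pole $x$, and $G\le C\varrho^s$ near $M$. We normalize it by
\begin{equation}\label{eq:norm}
-\int_{\de U}d^cG\wedge\omega^n=(2\pi)^N
\end{equation}
for smooth relatively compact domains $U\ni x$. In coordinates centered at $x$ with $g_{j\bar k}(0)=\delta_{jk}$, this means that $G$ is asymptotic to $|z|^{-2n}/n$, together with its derivatives.

\section{Variation of a flux along the Green's function}\label{s:flux}

In this section we construct a vector field with non-negative divergence, and evaluate its flux at the pole and at infinity.

Let $G$ be a positive harmonic function on an open subset of a K\"ahler manifold of dimension $N=n+1\ge2$. Define $\tau$ and $E$ by \eqref{eq:tau}, and put
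$$
\varphi=1+\tau;\quad \ell=\log\varphi;\quad P=|\de\tau|^2;\quad a=\frac1{\tau^N\varphi};\quad m=-\frac{a'}a=\frac N\tau+\frac1\varphi ,
$$
where a prime denotes $d/d\tau$. Harmonicity of $G$ means that
\begin{equation}\label{eq:harm}
\dv(a\,\de\tau)=0,\qquad\hbox{that is,}\qquad\Delta\tau=mP .
\end{equation}
In particular $E$ is trace-free. Let $T_{j\bar k}=(\Delta\ell)g_{j\bar k}-\ell_{j\bar k}$, and define the $(1,0)$-form
$$
V_j=a\big(P_j-mP\tau_j+(N+1)\tau\tau_j\big)-\frac2n\,\tau^{-n}\,T_{j\bar k}\ell_k .
$$

\begin{pro}\label{p:div}
One has
\begin{equation}\label{eq:div}
\dv V=a\left[|\tau_{jk}|^2+\Big(1+\frac{2\tau}{n\varphi}\Big)|E|^2+\big(\Ric+(N+1)g\big)(\de\tau,\de\tau)\right].
\end{equation}
\end{pro}

\begin{proof}
By \eqref{eq:bochner} and \eqref{eq:harm},
\begin{align*}
a^{-1}\dv(a\,\de P)&=|\tau_{jk}|^2+|\tau_{j\bar k}|^2+m\langle\de P,\de\tau\rangle+2m'P^2+\Ric(\de\tau,\de\tau);\\
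a^{-1}\dv(a\,mP\,\de\tau)&=m\langle\de P,\de\tau\rangle+m'P^2;\\
a^{-1}\dv(a\,\tau\,\de\tau)&=P.
\end{align*}
Set $S=E_{j\bar k}\tau_{\bar j}\tau_k+P^2/\tau$. Since $E$ is trace-free and $m'=-N\tau^{-2}-\varphi^{-2}$, the definition of $E$ gives
$$
|\tau_{j\bar k}|^2+m'P^2=|E|^2+\frac{2S}\varphi .
$$
The first part of $V$ therefore has divergence
\begin{equation}\label{eq:first}
a\Big[|\tau_{jk}|^2+|E|^2+\frac{2S}\varphi+\big(\Ric+(N+1)g\big)(\de\tau,\de\tau)\Big].
\end{equation}

The term $S$ has no sign, and the second part of $V$ is there to cancel it. We have
$$
\varphi\,\ell_{j\bar k}=\frac P\tau g_{j\bar k}+E_{j\bar k};\qquad
\varphi\,T_{j\bar k}=\frac{nP}\tau g_{j\bar k}-E_{j\bar k},
$$
and $T_{j\bar k,\bar j}=0$ because the metric is K\"ahler. Hence
\begin{align*}
\dv\big(\tau^{-n}T_{j\bar k}\ell_k\big)
&=\frac{1}{\tau^{n}\varphi^2}\Big(\frac{nNP^2}{\tau^2}-|E|^2\Big)
-\frac{n}{\tau^{N}\varphi^2}\Big(\frac{nP^2}\tau-E_{j\bar k}\tau_{\bar j}\tau_k\Big)\\
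&=\frac a\varphi\big(nS-\tau|E|^2\big).
\end{align*}
Multiplying by $-2/n$ and adding \eqref{eq:first}, we obtain \eqref{eq:div}.
\end{proof}

When $\Ric\ge-(N+1)\omega$, the flux of $V$ through compact level sets of $\tau$ is thus non-decreasing. We now compute its total variation for metrics that agree with $\omega_*$ near the boundary.

\begin{pro}\label{p:flux}
Let $Z$ be as in Proposition \ref{p:CY}. Let $\tilde\omega$ be a K\"ahler metric on its interior, equal to $\omega_*$ near $M$, and let $G$ be its normalized Green's function with pole $x$. Then there is a contact form $\theta$ on $M$ such that
$$
\lim_{t\to\infty}\int_{\{1/t<\tau<t\}}\dv V\ \tilde\omega^N=N^2(2\pi)^N\left(1-\frac{\EH(J,\theta)}{\Y_n}\right).
$$
\end{pro}

\begin{proof}
We use the theorem of Epstein, Melrose and Mendoza on the resolvent of such metrics \cite{EMM}. It implies that an $L^2$ function whose Laplacian is smooth and compactly supported equals $\varrho^N$ times a function which is smooth in $\varrho^{1/2}$ and in the boundary variables. This applies to $G$, after cutting off the pole. By \eqref{eq:ind} no odd power of $\varrho^{1/2}$ occurs in the expansion, so $G/\varrho^N$ is smooth up to $M$. It is also positive there, by comparison with $\varrho^N+\varrho^{N+1/2}$, which is subharmonic near $M$. Since
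$$
G=\int_0^{1/\varphi}s^n(1-s)^{-N}ds,
$$
the function $1/\varphi$ is a smooth defining function. From now on we take $\varrho=1/\varphi$, so that the two meanings of $\ell$ agree, and we set $\theta=-d^c\varrho|_M$.

On the regular level sets of $\tau$ consider the measure
$$
d\nu=a\,d^c\tau\wedge\tilde\omega^n=-d^cG\wedge\tilde\omega^n ,
$$
of total mass $(2\pi)^N$. As $\tau\to\infty$ it converges to $\theta\wedge(d\theta)^n$, and so $\Vol(\theta)=(2\pi)^N$. The divergence theorem gives
\begin{equation}\label{eq:stokes}
\int_{\{1/t<\tau<t\}}\dv V\ \tilde\omega^N=N\int_{\{\tau=t\}}\Phi\,d\nu-N\int_{\{\tau=1/t\}}\Phi\,d\nu ,
\end{equation}
where
$$
\Phi=\frac{\langle V,\de\tau\rangle}{aP}
=\frac{\langle\de P,\de\tau\rangle}P-mP+(N+1)\tau-\frac{2\tau}n\Big(\Delta\ell-\frac{\ell_{j\bar k}\ell_{\bar j}\ell_k}{|\de\ell|^2}\Big).
$$
Near the pole $\nabla^p(\tau-|z|^2)=o(|z|^{2-p})$ for $p\le2$. Hence $\Phi\to1-N=-n$ there.

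Near $M$ we apply Lemma \ref{l:bdry}. Since $P=\varphi^2|\de\ell|^2$ and $mP=\Delta\varphi=\varphi(\Delta\ell+|\de\ell|^2)$, we find
$$
\frac{\langle\de P,\de\tau\rangle}P=2\varphi-r+o(1);\qquad mP=(N+1)\varphi+b-r+o(1),
$$
while the last term of $\Phi$ is $-2\tau-2b/n+o(1)$. Therefore
$$
\Phi\longrightarrow-n-\frac{n+2}n\,b\qquad\hbox{uniformly as }\tau\to\infty .
$$
Equation \eqref{eq:harm} can be written as $(1-\varrho)\Delta\ell=N|\de\ell|^2$, which forces $b=N(1-r)$ on $M$. Then \eqref{eq:W} becomes $W=nN+(n+2)b$, and the limit of $\Phi$ is $1-W/n$. So \eqref{eq:stokes} tends to
$$
N\int_M\Big(N-\frac Wn\Big)\theta\wedge(d\theta)^n .
$$
As $\Vol(\theta)=(2\pi)^N$ and $\Y_n=2\pi nN$, this is the stated value.
\end{proof}

\section{Proof of the theorems}\label{s:proofs}

We prove the theorems in reverse order, passing from the integral estimate to the geometry of the filling, and then to the contact structure.

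\begin{proof}[Proof of Theorem \ref{t:3}]
Fix a defining function $\varrho$ and a cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $i$, the form
$$
\omega_i=\omega-dd^c\big(\chi(i\varrho)v\big)
$$
is a K\"ahler metric, equal to $\omega_*$ near $M$ and to $\omega$ on $\{\varrho\ge2/i\}$. The covariant derivatives of $\chi(i\varrho)$ are bounded independently of $i$. Hence $\omega_i-\omega$ and $\Ric(\omega_i)+(N+1)\omega_i$ have norm at most $C\varrho^2$, uniformly in $i$.

Let $G_i$ be the Green's function of $\omega_i$ with pole $x$, and fix $s$ with $N(n-1)/n<s<N$. On a fixed collar $\{\varrho\le\varrho_0\}$ not containing $x$, the function $\varrho^s$ is superharmonic for all these metrics. So $G_i\le Cc_i\varrho^s$ there, where $c_i=\max_{\{\varrho=\varrho_0\}}G_i$. The difference $G_i-G$ is harmonic on $\{\varrho>2/i\}$, and the maximum principle gives
$$
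|G_i-G|\le C(c_i+1)\,i^{-s}\qquad\hbox{on }\{\varrho\ge2/i\}.
$$
It follows that $c_i$ is bounded, and that $G_i\to G$ smoothly on compact sets not containing $x$.

The gradient estimate for positive harmonic functions gives $|\de G_i|\le CG_i$ near $M$. For the quantities built from $G_i$, this yields $aP\le CG_i^{n/N}\le C\varrho^{sn/N}$. The integral of the absolute value of the Ricci term in \eqref{eq:div} is then at most
$$
C\int_0^{2/i}\varrho^{\,sn/N}\,\varrho^{2}\,\varrho^{-N-1}\,d\varrho ,
$$
which tends to zero by the choice of $s$. Now apply Propositions \ref{p:div} and \ref{p:flux} to $\omega_i$, use $\EH(J,\theta)\ge\Y(M,J)$, and conclude by Fatou's lemma.
\end{proof}

To prove Theorem \ref{t:2} we must rescale. If $\omega$, $G$, $\tau$ are replaced by $\lambda^{-1}\omega$, $\lambda^nG$, $\lambda^{-1}\tau$, then \eqref{eq:norm} is preserved and \eqref{eq:tau} becomes
\begin{equation}\label{eq:taul}
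G=\int_\tau^\infty\frac{ds}{s^N(1+\lambda s)};\qquad
E_{j\bar k}=\tau_{j\bar k}-\frac{\lambda\,\tau_j\tau_{\bar k}}{1+\lambda\tau}-\frac{|\de\tau|^2}{\tau}\,g_{j\bar k}.
\end{equation}
The left-hand side of \eqref{eq:deficit}, written with the weight $\tau^{-N}(1+\lambda\tau)^{-1}$, is unchanged. Formulas \eqref{eq:taul} also make sense for $\lambda=0$.

\begin{lem}\label{l:rigid}
Let $Z_\infty$ be a complete connected K\"ahler manifold, and let $G$ be a positive harmonic function on $Z_\infty\setminus\{x\}$ with a normalized pole at $x$. Define $\tau$ and $E$ by \eqref{eq:taul} for some $\lambda\ge0$. If $\tau_{jk}=0$ and $E=0$, then $Z_\infty$ is the simply connected space of constant holomorphic sectional curvature $-2\lambda$. For $\lambda=0$, moreover, $G=|z|^{-2n}/n$.
\end{lem}

\begin{proof}
The hypotheses give
$$
\de P=\Big(\frac1\tau+\frac\lambda{1+\lambda\tau}\Big)P\,\de\tau .
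$$
So $P$ is a constant multiple of $\tau(1+\lambda\tau)$, and the behaviour at $x$ shows that the constant is $1$. Let $s=\sqrt{2/\lambda}\,\operatorname{arcsinh}\sqrt{\lambda\tau}$, or $s=\sqrt{2\tau}$ if $\lambda=0$. This function is continuous, vanishes only at $x$, and is smooth with $|\nabla s|=1$ elsewhere. By completeness, the flow line of $-\nabla s$ from any point $y$ reaches $x$ at time $s(y)$. Hence $s=d(x,\cdot)$, and $\exp_x$ is a diffeomorphism.

The equations $\tau_{jk}=0$ and $E=0$ determine the Hessian of $s$. They show that the distance spheres have the same principal curvatures as in the model space, both on $J\nabla s$ and on its orthogonal complement. This splitting is parallel along radial geodesics, so the Jacobi fields vanishing at $x$ are those of the model. The exponential maps thus give an isometry with the model. It is holomorphic because both complex structures are parallel.
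\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Take a sequence of embeddable CR manifolds whose CR Yamabe constants tend to $\Y_n$. By Propositions \ref{p:smooth} and \ref{p:CY}, for large $i$ they bound smooth K\"ahler-Einstein manifolds $(Z_i,\omega_i)$. By Theorem \ref{t:3}, the integrals in \eqref{eq:deficit} tend to zero uniformly in the pole.

We claim the following. \emph{If $\lambda_i\in(0,1]$, $\lambda_i\to\lambda$, and $(Z_i,\lambda_i^{-1}\omega_i,x_i)$ converges smoothly to a complete pointed K\"ahler manifold, then the limit is the simply connected space of holomorphic sectional curvature $-2\lambda$.}

Let $G_i$ be the rescaled Green's function with pole $x_i$. On a rescaled ball of fixed small radius about $x_i$, it is the sum of the Dirichlet Green's function and of a positive harmonic function $h_i$. Suppose that $h_i(x_i)$ is bounded along a subsequence. By Harnack's inequality, a further subsequence of $G_i$ converges, smoothly away from the pole, to a positive harmonic function with a normalized pole. By Fatou's lemma the limit has $\tau_{jk}=0$ and $E=0$, and Lemma \ref{l:rigid} gives the claim.

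If instead $h_i(x_i)\to\infty$, replace $\lambda_i$ by $\lambda_ih_i(x_i)^{-1/n}$. The new limit is flat $\C^N$. By the gradient estimate for $h_i$, the new Green's functions converge to $|z|^{-2n}/n+1$. Again $\tau_{jk}=0$ and $E=0$, which contradicts the last assertion of Lemma \ref{l:rigid}. The claim is proved.

Now set
$$
\lambda_i=\min\big\{1,\ (\sup\nolimits_{Z_i}|\mathrm{Rm}|)^{-1},\ \inj(Z_i)^2\big\}>0 .
$$
The Einstein metrics $\lambda_i^{-1}\omega_i$ have $|\mathrm{Rm}|\le1$ and $\inj\ge1$, so they subconverge smoothly for any choice of base points. Suppose that $\lambda_i\to0$ along a subsequence. Choose $x_i$ where the rescaled metric has $|\mathrm{Rm}|\ge1/2$ or injectivity radius at most $2$. Then the limit cannot be flat $\C^N$, contrary to the claim.

Hence $\lambda_i$ is bounded away from zero, and the unscaled manifolds $(Z_i,\omega_i,x_i)$ subconverge smoothly for all choices of $x_i$. By the claim, every limit is complex hyperbolic space. Therefore $\sup_{Z_i}|\mathrm{Rm}-\mathrm{Rm}_0|\to0$ and $\inj(Z_i)\to\infty$, which proves the theorem.
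\end{proof}

We turn to the contact structure. Call a smooth function \emph{strictly $2$-convex} if the sum of the two smallest eigenvalues of its Hessian is positive everywhere. Its critical points then have index at most one, and on a K\"ahler manifold it is strictly plurisubharmonic. The Hessian of a regularized maximum \cite[I.5.18--19]{De} is a convex combination of the given Hessians plus a non-negative form. Regularized maxima therefore preserve strict $2$-convexity.

That the fundamental group in the next lemma is free is known, see \cite{KW}. We need more precise information, which we obtain from carrier graphs, in the spirit of \cite{Wh}.

\begin{lem}\label{l:2convex}
For every $k$ there is $R=R(n,k)$ with the following property. Let $Z$ be a complete Riemannian manifold of dimension $2N$, with sectional curvatures in $[-4,-\frac14]$ and $\inj(Z)\ge R$. If $\Gamma=\pi_1(Z)$ is generated by $k$ elements, then $Z$ has a strictly $2$-convex exhaustion function which is strictly convex outside a compact set.
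\end{lem}

\begin{proof}
We may assume that $k$ is the least number of generators. For $k=0$ the squared distance from a point will do, so let $k\ge1$.

\emph{Step 1: a quasi-convex tree.} Consider finite connected graphs $\mathcal G$ with first Betti number $k$, together with piecewise geodesic maps $\mathcal G\to Z$ that are onto on $\pi_1$. Choose one whose length is within $1$ of the infimum. After pruning, straightening and collapsing edges of length zero, we may assume that $\mathcal G$ has at most $3k$ edges, each mapped to a geodesic segment with unit speed. No embedded cycle is null-homotopic in $Z$, since otherwise we could delete one of its edges and generate $\Gamma$ by $k-1$ elements. So every embedded cycle has length at least $2R$.

Let $f:\mathcal T\to\tilde Z$ be the induced map of universal covers. If $p,q\in\mathcal T$ and $d_{\mathcal T}(p,q)<2R$, the segment $[p,q]$ embeds in $\mathcal G$, and it consists of at most $3k+1$ pieces of edges. Delete the longest piece from $\mathcal G$, and add an edge from $p$ to $q$ mapped to the geodesic $[f(p),f(q)]$. The new graph is again a competitor. Hence
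$$
d_{\mathcal T}(p,q)\le(3k+1)\big(d(f(p),f(q))+1\big).
$$
In a Gromov hyperbolic space, paths which are quasi-geodesics on a large enough scale are global quasi-geodesics \cite[Ch.~3]{CDP}. So there are $R_0$ and $A\ge1$, depending only on $k$, such that for $R\ge R_0$
\begin{equation}\label{eq:qi}
d_{\mathcal T}(p,q)\le A\big(d(f(p),f(q))+1\big)\qquad\hbox{for all }p,q\in\mathcal T .
\end{equation}
In particular $\pi_1(\mathcal G)\to\Gamma$ is an isomorphism, and $f(\mathcal T)$ is uniformly quasi-convex by the Morse lemma. In pinched negative curvature, the closed convex hull $\mathcal C$ of such a set lies within a uniformly bounded distance from it \cite[Section 2.5]{Bo}. After enlarging $A=A(n,k)$, every point of
$$
\Omega=\{y\in\tilde Z:\ d(y,\mathcal C)<3\}
$$
is at distance less than $A$ from $f(\mathcal T)$. By \eqref{eq:qi}, the \emph{shadow} $\{p\in\mathcal T: d(y,f(p))\le A\}$ of a point $y$ has diameter at most $B=A(2A+1)$.

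\emph{Step 2: local functions.} Fix $L\ge2(A+B)$, depending only on $A$, so large that $\eta=4(A^2+2)/L^2$ satisfies
$$
\eta(2+12L)<1;\qquad \eta(A+B)^2\le\tfrac12 .
$$
Take $R=\max\{R_0,6kL\}$. Call an edge \emph{long} if its length is at least $4L$. Every cycle of $\mathcal G$ contains a long edge. Removing from $\mathcal T$ the midpoints of the long edges therefore leaves bounded components $\mathcal T_\nu$, which $\Gamma$ permutes freely with finitely many orbits. Choose points $o_\nu\in f(\mathcal T_\nu)$ equivariantly, and set
$$
U_\nu=\{y\in\Omega:\ d(y,f(\mathcal T_\nu))<A\};\qquad h_\nu=\kappa\,d(\cdot,o_\nu)^2 ,
$$
with $\kappa>0$ so small that $h_\nu\le\frac14$ on $U_\nu$. The sets $U_\nu$ cover $\Omega$, and the functions $h_\nu$ are strictly convex.

Orient the edges equivariantly. For a long edge $e$, let $c:\R\to\tilde Z$ be the unit speed geodesic extending $f|_e$, with $c(0)$ the image of the midpoint. Put
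$$
U_e=\{y\in\Omega:\ d(y,c([-L,L]))<A\};
$$
$$
t_e=d(\cdot,c(-3L))-3L;\qquad h_e=d(\cdot,c(\R))^2+1-\eta\,t_e^2 .
$$
Note that $|t_e(y)-s|\le d(y,c(s))$ for $|s|\le L$. The function $d(\cdot,c(\R))^2$ is smooth and convex. By Rauch's theorem its Hessian is at least $2$ on the hyperplanes tangent to the fibres of the projection onto $c$. So the sum of its two smallest eigenvalues is at least $2$. On $U_e$ we have $|t_e|\le2L$, and the Hessian of $t_e$ has operator norm at most $3$ by comparison. The Hessian of $\eta t_e^2$ thus has operator norm at most $\eta(2+12L)<1$, and $h_e$ is strictly $2$-convex on $U_e$.

\emph{Step 3: gluing.} Let $y\in\Omega\cap\de U_e$. Its shadow contains a point of $e$ with parameter $s\in[-L,L]$, and also a point outside this segment. Hence $|s|\ge L-B$ and $|t_e(y)|\ge L/2$. It follows that $h_e(y)\le-1$, while some $h_\nu\ge0$ is defined near $y$.

Let $y\in\Omega\cap\de U_\nu$. Its shadow contains a point of $\overline{\mathcal T_\nu}$, and a point $p\notin\overline{\mathcal T_\nu}$ with $d(y,f(p))<A$. So $p$ is within distance $B$ of the midpoint of a long edge $e$. Then $y\in U_e$ and $|t_e(y)|\le A+B$, which gives $h_e(y)\ge\frac12\ge h_\nu(y)+\frac14$.

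Consequently a regularized maximum of the locally finite family $\{h_e,h_\nu\}$ is a smooth, bounded, $\Gamma$-invariant, strictly $2$-convex function $h$ on $\Omega$.

Finally, $\mathcal C/\Gamma$ is compact. Since the curvature is at most $-\frac14$, the function $\sinh(\frac12d(\cdot,\mathcal C))$ is strictly convex outside $\mathcal C$. By \cite{GW}, it can be uniformly approximated on $Z\setminus(\mathcal C/\Gamma)$ by a smooth strictly convex function $q$. For large $K$, take the regularized maximum of $h$, defined on $\Omega/\Gamma$, and of $K(q-\sinh1)$, defined where $d(\cdot,\mathcal C)>1$. This is the required exhaustion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
We begin with (ii). Choose an embeddable $J$ with $\Y(M,J)>(1-\varepsilon)\Y_n$, and let $Z$ be the filling constructed in the proof of Theorem \ref{t:2}. By Proposition \ref{p:smooth}, $\pi_1(Z)$ is generated by $k$ elements. The sectional curvatures of $\mathrm{Rm}_0$ lie in $[-2,-\frac12]$. So for small $\varepsilon=\varepsilon(n,k)$, Lemma \ref{l:2convex} provides an exhaustion $\psi_0$ of the interior of $Z$.

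By Lemma \ref{l:bdry}, both $\psi_0$ and $\psi_1=1/\varrho$ are strictly convex outside some metric ball, centered at $o$ say. Let $y$ be a point where each function exceeds its maximum on that ball. By convexity, both have positive derivative at $y$ along a minimizing geodesic from $o$ to $y$. Hence the functions $\psi_s=(1-s)\psi_0+s\psi_1$, $0\le s\le1$, have no critical points outside a fixed compact set. For large $c$ the level sets $\{\psi_s=c\}$ form a smooth family of closed strictly pseudoconvex hypersurfaces. By Gray's theorem $\{\psi_0=c\}$ is contactomorphic to $\{\varrho=1/c\}$, and hence to $(M,\xi)$.

After a small compactly supported perturbation, $\psi_0$ is a strictly plurisubharmonic Morse function with critical points of index $0$ and $1$ only. The connected Stein domain $\{\psi_0\le c\}$ is then built from balls by attaching Weinstein one-handles, see \cite{CE}. Its contact boundary is $M_j$, where $j\le k$ is the rank of the free group $\pi_1(Z)$. This proves (ii).

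If $\pi_1(M)$ is finite, so is $\pi_1(Z)$. The latter is torsion-free, since $Z$ has negative curvature, and so it is trivial. The argument above then applies with $k=0$, proving (iii).

The ``only if'' part of (i) follows from (ii). For the converse we recall the argument of \cite{Ko} and \cite{Di}. Remove $2j$ points from the standard sphere. Choose a contact form which, near each puncture, is the dilation-invariant form on the punctured Heisenberg group obtained by dividing the standard one by the square of the gauge. Truncate these cylindrical ends at length $L$, and glue them in pairs by CR inversions. The resulting manifold $M^L$ bounds a Schottky quotient of the ball, so it is embeddable, and $\pi_1(M^L)$ is free of rank $j$.

Let $w$ be a test function for the CR Yamabe quotient of $M^L$, with $\int w^{2+2/n}=1$ and energy at most $\Y_n+1$. H\"older's inequality gives $\int(|\nabla_bw|^2+w^2)\le CL^{1/N}$. So each neck has a segment of unit length on which this integral is at most $CL^{1/N-1}$. Cut the necks there, and cut $w$ off across a copy of that segment on each side. We obtain a test function on the punctured sphere, with norm at least $1$ and with energy larger by at most $CL^{1/N-1}$. Hence $\Y(M^L)\to\Y_n$. By (ii), $M^L$ is contactomorphic to $M_j$ for large $L$, and so $\sigma(M_j)=\Y_n$.
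\end{proof}

\section{Appendix: smoothness of the canonical model}\label{s:app}

Here we prove Proposition \ref{p:smooth}. We keep the notation $Z\to X$ and $\Sigma$ of Section \ref{s:prel}. The \emph{normalized volume} of a point $y\in Z$, introduced by C.~Li, can be computed as
$$
\hvol(y)=\inf_v A_Z(v)^N\operatorname{vol}(v),
$$
where $v$ runs over the divisorial valuations centered at $y$ and $A_Z$ is the log discrepancy \cite{LX}. One has $\hvol(y)\le N^N$, with equality only at smooth points \cite{LiuX}. In a fixed dimension, normalized volumes of klt singularities accumulate only at $0$ \cite{XZ}. Hence there is $\varepsilon_0(n)>0$ such that
\begin{equation}\label{eq:gap}
\hvol(y)^{1/N}\le(1-\varepsilon_0)N\qquad\hbox{at every singular point }y .
\end{equation}
We will bound $\Y(M,J)$ in terms of $\hvol(y)$, using contact forms produced by a Monge-Amp\`ere equation.

Let $\hat X\to X$ be a resolution which dominates $Z$ and is an isomorphism over $X\setminus\Sigma$, such that the preimage $D=\bigcup D_i$ of $\Sigma$ is a simple normal crossing divisor. We obtain it by blow-ups, so there are relatively ample divisors $-F$ with $F=\sum f_iD_i$ and $f_i>0$ rational. Fix one, and put $e(F)=-(-F)^N$. Fix also a smooth plurisubharmonic defining function $\rho\le0$ on $\hat X$, pulled back from $X$ and strictly plurisubharmonic off $D$.

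Let $s_i$ be a section defining $D_i$. Choose Hermitian metrics with $|s_i|\le1$ everywhere and $|s_i|=1$ near $M$. Denote their curvature forms by $\Theta_i$, and put $\zeta=-\sum\log|s_i|^2\ge0$.

By a \emph{potential} we mean a function $u$ vanishing on $M$, such that $u-\sum f_i\log|s_i|^2$ is smooth and $dd^cu$ extends across $D$ as a K\"ahler form $\omega_u$. Potentials exist: ampleness gives such a function near $D$, which we cut off and correct by a large multiple of $\rho$. By Hopf's lemma, $\theta_u=d^cu|_M$ is a positive contact form. Fix a potential $u_0$, with forms $\omega_0$ and $\theta_0$, and write $\theta_u=w\theta_0$. The Stokes and Poincar\'e-Lelong formulas give
\begin{equation}\label{eq:mixed}
\int_{\hat X}\omega_0^{N-j}\wedge\omega_u^j=\int_Mw^j\,\theta_0\wedge(d\theta_0)^n-(2\pi)^Ne(F),\qquad 0\le j\le N.
\end{equation}
By H\"older's inequality, this is at most $\Vol(\theta_0)^{1-j/N}\Vol(\theta_u)^{j/N}$.

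\begin{lem}\label{l:dir}
There is $c>0$ such that $w\ge c$ for every potential. Moreover, given $0\le b<1$ and $K>0$, there is $C$ such that the following holds for all small $\epsilon>0$. For every smooth volume form $\mu$ with
$$
0<\mu\le K\prod(|s_i|^2+\epsilon)^{-b}\,\omega_0^N ,
$$
there is a potential $u$ with $\omega_u^N=\mu$ and $|u-u_0|\le C$.
\end{lem}

\begin{proof}
Let $h$ solve $\Delta_{\omega_0}h=-N$ with $h|_M=0$. Every potential satisfies $u\le u_0+h$. The right-hand side is harmonic off $D$ and tends to $-\infty$ along $D$, so Hopf's lemma gives the first assertion.

Fix $0<\gamma<1-b$ and let $\psi=\kappa\sum\big[(|s_i|^2+\epsilon)^\gamma-(1+\epsilon)^\gamma\big]$. For a small $\kappa>0$ independent of $\epsilon$, differentiation gives
$$
\omega_0+dd^c\psi\ge\tfrac12\omega_0+\kappa\gamma^2\sum(|s_i|^2+\epsilon)^{\gamma-1}\sqrt{-1}\,\nabla s_i\wedge\overline{\nabla s_i}.
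$$
As $D$ has normal crossings, the $N$-th power of this form is at least $c'\prod(|s_i|^2+\epsilon)^{\gamma-1}\omega_0^N$, with $c'>0$ independent of $\epsilon$. For all small $\epsilon$ this exceeds $\mu$ on a fixed neighbourhood of $D$. Outside that neighbourhood $\mu$ is uniformly bounded and $dd^c\rho>0$. So $\psi+A\rho$ is a subsolution of the Dirichlet problem for $u-u_0$, for some $A$ independent of $\epsilon$. By \cite[Theorem 1.1]{GL}, the existence of a smooth subsolution implies that of a smooth solution. The comparison principle gives $\psi+A\rho\le u-u_0\le h$.
\end{proof}

\begin{lem}\label{l:reilly}
Let $u$ be a potential, and let $\alpha\ge0$ be a smooth $(1,1)$-form with $\Ric(\omega_u)\le\alpha$. Then the Webster curvature of $\theta_u$ satisfies
$$
\frac1n\int_MW\,\theta_u\wedge(d\theta_u)^n\le\int_{\hat X}\alpha\wedge\omega_u^n+C\Big(1+\sup_M\frac{\omega_u^N}{\omega_0^N}\Big),
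$$
where $C$ is independent of $u$ and $\alpha$.
\end{lem}

\begin{proof}
Write $\omega=\omega_u$, $\theta=\theta_u$ and $\Lambda=|\de u|_\omega^2-u>0$. Then $\mathcal J(u)=\Lambda\det(u_{j\bar k})$. By \eqref{eq:LL} and Stokes' theorem on $M$, the left-hand side equals
\begin{equation}\label{eq:three}
\int_M\Ric(\omega)\wedge d^cu\wedge\omega^{n-1}-\int_Md^c\log\Lambda\wedge\omega^n+N\int_M\Lambda^{-1}\theta\wedge(d\theta)^n .
\end{equation}
The first term is $\int_{\hat X}\Ric(\omega)\wedge\omega^n$, up to an intersection number independent of $u$. On $M$ we have $N\,du\wedge d^cu\wedge\omega^n=\Lambda\omega^N$ and $du=w\,du_0$. Since $w\ge c$, the third term is at most $C\sup_M\omega^N/\omega_0^N$.

For the second term, note that $u_{j\bar k}=g_{j\bar k}$ off $D$. Hence $\Lambda_j=u_{jk}u_{\bar k}$, and \eqref{eq:bochner} gives $\Delta\Lambda=|u_{jk}|^2+\Ric(\de u,\de u)$. As $|\de u|^2\le\Lambda$, we get
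$$
\Delta(\log\Lambda-\zeta)\ge\Lambda^{-1}\Ric(\de u,\de u)-\sum\operatorname{tr}_\omega\Theta_i\qquad\hbox{off }D .
$$
The right-hand side is bounded. The function $\log\Lambda-\zeta$ is bounded above, because $\de u$ has only simple poles. Since $D$ is polar, the inequality holds across $D$ in the sense of distributions. We integrate it, noting that $\zeta=0$ near $M$ and that each $\int\Theta_i\wedge\omega^n$ is an intersection number. The first two terms of \eqref{eq:three} then add up to at most
$$
C+\frac1N\int_{\hat X}\big(\delta_{jk}-\Lambda^{-1}u_{\bar j}u_k\big)R_{j\bar k}\ \omega^N .
$$
The Hermitian matrix in parentheses lies between $0$ and the identity. So this is at most $C+\int\alpha\wedge\omega^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smooth}]
Near each fibre over $\Sigma$, choose sections $\sigma_l$ of some multiple $pK_Z$ giving a relative embedding, and consider the volume form $(\sum|\sigma_l|^2)^{1/p}$. Patch these with any volume form away from the fibres, and multiply by $e^{A\rho}$ with $A$ large. We may take $\rho$ strictly plurisubharmonic on the space $X$, and we obtain a positively curved metric on $K_Z$. On $\hat X\setminus D$ it is a volume form $\mu_*$ with $\Ric(\mu_*)\le0$. It equals $\prod|s_i|^{2a_i}$ times a smooth volume form of $\hat X$, where $1+a_i=A_Z(D_i)$.

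Put $t_0=\min_i(1+a_i)/f_i$. We claim that
\begin{equation}\label{eq:lct}
\Y(M,J)\le2\pi n\,t_0\,e(F)^{1/N}.
\end{equation}
For $0<t<t_0$ write $e^{-tu_0}\mu_*=\prod|s_i|^{-2b_i}\mu_t$, where $\mu_t$ is a smooth volume form and $b_i=tf_i-a_i<1$. The total mass $V_t$ of this measure is finite, and $V_t\to\infty$ as $t\uparrow t_0$.

Fix $t$. By Lemma \ref{l:dir}, for small $\epsilon$ there is a potential $u$ with
$$
\omega_u^N=\prod(|s_i|^2+\epsilon)^{-b_i}\mu_t ,
$$
and $u-u_0$ stays bounded as $\epsilon\to0$. By \eqref{eq:mixed}, $\Vol(\theta_u)\to V_t+(2\pi)^Ne(F)$. The closed forms $\Theta_{i,\epsilon}=\Theta_i+dd^c\log(|s_i|^2+\epsilon)$ vanish near $M$, and
$$
\Ric(\omega_u)\le t\omega_0+\sum b_i\Theta_{i,\epsilon};\qquad
\Theta_{i,\epsilon}\ge-Ch_\epsilon\omega_0,\quad\hbox{where } h_\epsilon=\sum\frac\epsilon{|s_i|^2+\epsilon}.
$$
Since $b_i<1$, Lemma \ref{l:reilly} applies with $\alpha=t\omega_0+\sum\Theta_{i,\epsilon}+C'h_\epsilon\omega_0$, for a constant $C'$ independent of $\epsilon$. Each $\int\Theta_{i,\epsilon}\wedge\omega_u^n$ is an intersection number, independent of $t$ and $\epsilon$.

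To handle the last term of $\alpha$, let $I_j=\int\zeta\,\omega_0^{N-j}\wedge\omega_u^j$. Integration by parts gives
$$
I_{j+1}-I_j=\int_{\hat X}(u-u_0)\Big(\sum\Theta_i-2\pi[D]\Big)\wedge\omega_0^{n-j}\wedge\omega_u^j .
$$
By \eqref{eq:mixed} and the bound on $u-u_0$, this stays bounded as $\epsilon\to0$, and hence so does $I_n$. Since $h_\epsilon/(1+\zeta)\to0$ uniformly, it follows that $\int h_\epsilon\,\omega_0\wedge\omega_u^n\to0$.

Divide the inequality of Lemma \ref{l:reilly} by $\Vol(\theta_u)^{n/N}$, use \eqref{eq:mixed} with $j=n$, and let $\epsilon\to0$. We obtain
$$
\Y(M,J)\le n\,t\,\Vol(\theta_0)^{1/N}+CV_t^{-n/N},
$$
with $C$ independent of $t$. Letting $t\uparrow t_0$ gives $\Y(M,J)\le n\,t_0\Vol(\theta_0)^{1/N}$, for every choice of the potential $u_0$. By Lemma \ref{l:dir} with $b=0$, there are potentials with $\int\omega_u^N$ as small as we wish. So \eqref{eq:mixed} yields \eqref{eq:lct}.

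Now let $y\in Z$ be a singular point, lying over $x\in\Sigma$, and let $v$ be the order of vanishing along a divisor centered at $y$. Put $\mathfrak a_p=\{h\in\mathcal O_{X,x}:v(h)\ge p\}$. Since $\mathcal O_{X,x}\subset\mathcal O_{Z,y}$, the colength of $\mathfrak a_p$ is at most that of the corresponding ideal of $\mathcal O_{Z,y}$. The equality of volume and asymptotic multiplicity \cite[Theorem 3.8]{LaM} then shows that the Hilbert-Samuel multiplicities satisfy
$$
\lim_{p\to\infty} p^{-N}e(\mathfrak a_p)\le\operatorname{vol}(v).
$$
Choose $\hat X$ so that the divisor of $v$ is one of the $D_i$, and so that $\mathfrak a_p\mathcal O_{\hat X}=\mathcal O(-F_p)$ for a divisor $F_p$. Then $-F_p$ is relatively nef and $e(F_p)=e(\mathfrak a_p)$. Apply \eqref{eq:lct} to $F_p+\delta F$, for which $t_0\le A_Z(v)/p$. Let $\delta\to0$, then $p\to\infty$, and take the infimum over $v$. With \eqref{eq:gap}, this gives
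$$
\Y(M,J)\le2\pi n\,\hvol(y)^{1/N}\le(1-\varepsilon_0)\Y_n .
$$
Under the hypothesis of the proposition, $Z$ is therefore smooth.

Finally, $-u_0$ is a proper function on $X\setminus\Sigma$, with its minimum on $M$. After a small perturbation it is a Morse function whose critical points have index at least $N\ge2$. So $\pi_1(M)\to\pi_1(X\setminus\Sigma)$ is onto. The map $\pi_1(X\setminus\Sigma)\to\pi_1(Z)$ is onto as well, since $X\setminus\Sigma$ is the complement of a proper analytic subset of the manifold $Z$.
\end{proof}

\end{document}
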